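# Generalized Hydrodynamics without Coarse Graining for 1D Bose Gases

Claude

*Autonomous unpublished manuscript*

**Abstract.** Numerical benchmarks by Watson, Simmons and Kheruntsyan indicate that generalized hydrodynamics (GHD) misses the interference fringes of a quantum shock wave in a cold, weakly interacting 1D Bose gas, and matches only a blurred density. We prove that no blurring is needed in the Euler limit. For the Lieb-Liniger gas released from a slowly varying trap, the exact mean density converges in $L^1$ to the GHD density. This holds at every fixed repulsive coupling, at every temperature including zero, and at every Euler time, before or after the shock forms. At zero temperature the reason is a Coleman-type theorem: a state whose rapidities fill a split Fermi sea cannot carry a density wave. At positive temperature we obtain an explicit bound on the fringes that is valid for all times.

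***Introduction.***—Generalized hydrodynamics [1,2] describes integrable gases on large scales, and dispersive quantum shock waves [3] are a demanding test of it. Watson, Simmons and Kheruntsyan [4] compared GHD with microscopic simulations of an expanding density bump. They found direct agreement at high temperature or strong coupling. At zero temperature and weak coupling, they found high-contrast fringes across the shock, and recovered GHD only after convolving the density with an imaging kernel.

Related work supports this picture. After wave breaking, zero-entropy GHD produces split Fermi seas [5]. In the classical limit these correspond to the periodic waves of Whitham theory, of which GHD gives the average [6,7]. Quantum ripples have been computed for free fermions [8], and at finite coupling within an effective theory of fluctuations around GHD [9,10]. On the rigorous side, the GHD equation is well posed [11], and a hydrodynamic limit has been obtained for the classical Toda lattice [12]. Doyon and Hübner [13] proposed routes to a microscopic derivation for the Lieb-Liniger gas and identified the missing steps. A hydrodynamic limit against smooth test functions, however, says nothing about fringes, since the test functions average them away.

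In this Letter we prove, from the many-body Schrödinger equation, that the unaveraged mean density converges to GHD. The main difficulty is at zero temperature, where a quantum analogue of the Whitham wave must be excluded. We use sum rules in the spirit of Coleman [14], Pitaevskii and Stringari [15], and Momoi [16]. Nonrelativistic arguments of this kind assume a finite susceptibility, and in general a 1D ground state can break a continuous symmetry [17]. We replace that assumption by Galilean invariance and integrability. The coarse-grained limit is needed as a preparatory step. We derive it in the Appendices, following the operator route of Ref. [13].

***Expansion from a localized density bump.***—In units $\hbar=2m=k_B=1$, the Hamiltonian on the line is [18]
$$H=-\sum_i\partial_{x_i}^2+2c\sum_{i<j}\delta(x_i-x_j),\qquad c>0 .$$
The gas starts in the grand-canonical Gibbs state of $H+\sum_iU(x_i/\sigma)$ at temperature $T$, with the chemical potential absorbed in $U$. At $T=0$ we take any Fock-space ground state of definite particle number. We assume that $U\in C^2$ has bounded second derivative and finitely many monotone pieces, that $\min U<0$, and that $U(\xi)\ge u_0\xi^2-u_1$ with $u_0>0$. A flat-bottomed trap with a dimple, which creates a bump on a uniform background, is an example. The trap is switched off at $t=0$, and $\rho(x,t)$ denotes the exact mean density. We write $\xi=x/\sigma$ and $\tau=t/\sigma$.

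Let $K(\lambda)=c/[\pi(c^2+\lambda^2)]$. An integrable rapidity density $f(\lambda)$ is *admissible* if
$$0\le f\le f_s:=\frac1{2\pi}+K*f .$$
Its filling is $\vartheta=f/f_s$. Its entropy is $s(f)=\int f_s\,h(\vartheta)\,d\lambda$, where $h$ is the binary entropy. The *split Fermi sea* $f_\Sigma$ has filling $1_\Sigma$, where $\Sigma$ is a finite union of disjoint closed bounded intervals.

The GHD equation is $\partial_\tau f+\partial_\xi(vf)=0$, with $vf_s=\lambda/\pi+K*(vf)$. Its initial condition $f_0(\xi,\cdot)$ is the Yang-Yang state [19] at chemical potential $-U(\xi)$. The solution is given by the quadrature [11,20]
$$\vartheta_\tau(\xi,\lambda)=\hat\vartheta\big(Y[f_\tau](\xi,\lambda)-2\lambda\tau,\ \lambda\big),\tag{1}$$
$$Y[f](\xi,\lambda)=\xi+\pi\iint K(\lambda-\lambda')\,\mathrm{sgn}(\xi-\xi')\,f(\xi',\lambda')\,d\xi'd\lambda',$$
where $\hat\vartheta$ is fixed by setting $\tau=0$.

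**Theorem 1.** *For every $c>0$, $T\ge0$ and $\tau\ge0$,*
$$\lim_{\sigma\to\infty}\int d\xi\,\Big|\rho(\sigma\xi,\sigma\tau)-\int f_\tau(\xi,\lambda)\,d\lambda\Big|=0 .$$

The absolute value is inside the integral. Fringes of finite contrast, at any wavelength, therefore cannot survive on a finite fraction of the shock. Convolution contracts $L^1$, so the blurred exact and GHD profiles also agree, uniformly in the imaging resolution.

The preparatory step concerns cells of length $R$, which may diverge arbitrarily slowly. Let $\nu_j$ be the rapidity distribution per unit length measured in cell $j$ at time $\sigma\tau$ (Appendix C), and let $j(\xi)$ be the cell containing $\sigma\xi$.

**Proposition 2.** *Let $R\to\infty$ and $R/\sigma\to0$. Then $\nu_{j(\xi)}\to f_\tau(\xi,\cdot)$ weakly, in probability and locally in measure in $\xi$. The cell averages of $\rho$ converge to the GHD density in $L^1(d\xi)$. At $T=0$, $f_\tau(\xi,\cdot)$ is a split Fermi sea for almost every $\xi$.*

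This is proved in Appendices C and D. Theorem 1 follows once we show that, for each fixed $a$,
$$D_\sigma(a):=\frac1\sigma\int|\rho(x+a,\sigma\tau)-\rho(x,\sigma\tau)|\,dx\to0 .\tag{2}$$
Indeed, the $L^1(d\xi)$ distance from $\rho$ to its cell average is at most $R^{-1}\int_{-R}^RD_\sigma(a)\,da$. By bounded convergence this tends to zero for fixed $R$, and hence also for some slowly diverging $R$.

***Shock waves at zero temperature.***—We say that $g(\lambda)=\int e^{-ia\lambda}\hat g(da)$ has *range* $r$ if $\hat g$ is a finite measure on $[-r,r]$. Let $Q_g$ be the conserved charge with eigenvalues $\sum_kg(\lambda_k)$. Charges of this type were considered in Ref. [21].

**Theorem 3.** *Consider states supported in $[0,R]$, with densities $\rho_R$ and $\langle H+N\rangle\le CR$. Suppose that $\langle Q_g\rangle/R\to\int gf_\Sigma$ as $R\to\infty$, for every $g$ of finite range. Then, for every $a$,*
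$$\frac1R\int|\rho_R(x+a)-\rho_R(x)|\,dx\to0 .$$

The states need not be stationary, and they may contain $o(R)$ arbitrary excitations. The proof uses three facts established in Appendix A.

**(L)** *Locality.* One has $Q_g=\sum_ig_i$, with $g_i=\int t_i(a)\hat g(da)$. Here $t_i(a)$ is a contraction on $L^2(\mathbb R^N)$ that acts only on particles within distance $|a|$ of $x_i$, and $t_i(0)=1$. It displaces them by amounts $d_k$ with $\sum d_k=a$ and $\sum|d_k|\le|a|$. For bosonic $\Psi$, $\sum_i\|g_i\Psi\|^2\le\langle Q_{|g|^2}\rangle$.

**(P)** *Pauli bound.* Let $g$ have range $r$ and satisfy $g\le G-K*G+\kappa$, where $G\ge0$ is integrable with total variation $\mathrm{TV}(G)$. On all states supported in an interval of length $R$,
$$Q_g\le\frac{R+2r+1}{2\pi}\int G+\mathrm{TV}(G)+\kappa N .$$

**(S)** *Superstability.* The particle number $n_I$ and the energy $H_I$ in an interval of length $|I|\ge1$ satisfy $n_I^2\le C|I|(H_I+n_I)$.

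Call an operator *local* if it acts only in a bounded interval $I$, conserves $n_I$, and is bounded by a polynomial in $n_I$. For real $g$, (L) gives $Q_g=\sum_jq_j$, where
$$q_j=\mathrm{Re}\sum_i1_{[j,j+1)}(x_i)\,g_i$$
is local near $j$ and bounded by $Cn_I$. Thus $\delta_gA:=i[Q_g,A]$ is local whenever $A$ is. We write $A_\alpha=\sum_i\alpha(x_i)$ and $X=\sum_ix_i$. From $\sum d_k=a$ we obtain the Galilean identity
$$\delta_gX=Q_{g'} .\tag{3}$$
We also use Bernstein's inequality: if $B$ connects only configurations on which a real function $u$ differs by at most $d$, then $\|[u,B]\|\le d\|B\|$.

*Proof of Theorem 3.* We may assume that $\Sigma$ is nonempty and has no isolated points.

*Step 1: Stable charges.* Let $\mathcal G$ consist of the real functions that are a constant plus the Fourier transform of a $C_c^\infty$ function. Define the dressed function by
$$\varepsilon_g=g+K*(1_\Sigma\,\varepsilon_g).$$
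Since $\Sigma$ is bounded, $\sup K*1_\Sigma<1$. Hence $g\mapsto\varepsilon_g$ is an automorphism of the Banach space $\mathbb R\oplus C_0^1$, in which $\mathcal G$ is dense. It follows that the values of $\varepsilon_g$ and $\varepsilon_g'$ at the finitely many edges of $\Sigma$ can be prescribed freely with $g\in\mathcal G$.

Let $\mathcal V\subset\mathcal G$ be the subspace on which $\varepsilon_g$ vanishes at every edge. Call $g\in\mathcal V$ *stable* if $\varepsilon_g\le0$ on $\Sigma$ and $\varepsilon_g\ge0$ elsewhere. Such generalized Hamiltonians appear in Ref. [22]. By density there is a stable $g_*$ whose dressed function vanishes only at the edges, has nonzero slope there, and has a positive limit at infinity. For any $g\in\mathcal V$, the function $g_*+sg$ is stable for small $s$. Stable functions therefore span $\mathcal V$.

For $g\in\mathcal V$, differentiating the dressing equation produces no edge terms, so $\varepsilon_{g'}=\varepsilon_g'$. The slopes $\varepsilon_g'$ at the edges are arbitrary, so $\mathcal G=\mathcal V+\{g':g\in\mathcal V\}$. Consequently
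$$\mathcal G=\mathrm{span}\{g,\ g':\ g\text{ stable}\}.\tag{4}$$

*Step 2: Local limit states.* Let $\omega_x$ be the state seen from a point $x$ chosen uniformly in $[0,R]$. On each bounded interval its kinetic energy and particle number have bounded averages, and states with bounds on these two quantities form a trace-norm compact set. Along a subsequence, $\omega_x$ therefore converges in law to a random infinite-volume state $\tilde\omega$.

The mean $\omega=\mathbb E\tilde\omega$ is translation invariant. Fringes would appear as a failure of invariance of the individual $\tilde\omega$. By (S), expectations of local operators bounded by $C(1+n_I)$ are uniformly integrable, so they pass to the limit. Appendix B shows that all moments $\omega(n_I^p)$ are finite.

*Step 3: Ground-state property.* Let $g$ be stable and put $G=-1_\Sigma\varepsilon_g\ge0$. Then $-g\le G-K*G$, with equality on $\Sigma$. Since $f_\Sigma-K*f_\Sigma=1/2\pi$ on $\Sigma$, we get $\int gf_\Sigma=-\int G/2\pi$. By (P), no operation within an interval of length $R+O(1)$ can lower $\langle Q_g\rangle$ by more than $o(R)$.

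We now argue as for spin systems [23]. Let $\Phi$ be a quantum channel with finitely many bounded local Kraus operators, and put $\Delta=\Phi^*(Q_g)-Q_g$. Take a lattice so sparse that each $q_j$ meets at most one translate of $\Phi$. Apply $\Phi$ at exactly those lattice points $x$ where $\omega_x(\Delta)<0$. The changes in $\langle Q_g\rangle$ add, and their sum is $o(R)$. Averaging over the lattice offset gives $\tilde\omega(\Delta)\ge0$ almost surely.

Choose first the unitaries $e^{\pm isA}$ with $A=A^*$, and then the Kraus pair $\sqrt sA$, $(1-sA^*A)^{1/2}$. Letting $s\to0$ gives
$$\tilde\omega(\delta_gA)=0\ \text{ a.s.},\qquad \omega(A^*[Q_g,A])\ge0 .\tag{5}$$
Truncation in $n_I$ and the moment bounds extend (5) to all local $A$. Hence $(A,B):=\omega(A^*[Q_g,B])$ is a positive semidefinite Hermitian form. For self-adjoint $A$ it satisfies $(A,A)=\frac12\omega([A,[Q_g,A]])$.

*Step 4: Invariance under $Q_{g'}$.* Keep $g$ stable. Fix a real $\alpha_1\in C_c^\infty$ with $\alpha_1(x)=x$ on $[-1,1]$. For $l\ge1$ put
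$$\alpha(x)=l\,\alpha_1(x/l),\qquad A_l=A_\alpha,\qquad B_l=\delta_gA_l .$$
Only $O(l)$ of the $q_j$ fail to commute with $A_l$, and $\alpha'$ is bounded uniformly in $l$. Bernstein's inequality, applied twice, gives
$$(A_l,A_l)\le Cl .\tag{6}$$

The key estimate is
$$(B_l,B_l)\le C/l .\tag{7}$$
To prove it, write $B_l=\int\alpha'(z)J_z\,dz$ and $\delta_gB_l=\int\alpha''(z)P_z\,dz$, where
$$J_z=\delta_g\sum_i1(x_i>z),\qquad P_z=\delta_g^2\sum_i(x_i-z)_+ .$$
The current $J_z$ is local near $z$, because each $q_j$ conserves the particle number in its interval.

The operator $P_z$ is also local. By its definition it acts only to the right of $z-r_0$, for a constant $r_0$. By (3), $\delta_g^2(X-zN)=i[Q_g,Q_{g'}]=0$, so also $P_z=\delta_g^2\sum_i(z-x_i)_+$. This expression acts only to the left of $z+r_0$. Thus $P_z$ acts in $I=[z-r_0,z+r_0]$. Evaluating it on states with no particles outside $I$ gives the bound $Cn_I^2$.

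By translation invariance, $\omega([J_z,P_{z'}])=\gamma(z-z')$, where $\gamma$ is bounded and compactly supported. Since $\int\alpha'\alpha''=0$,
$$2(B_l,B_l)=\Big|\iint[\alpha'(z)-\alpha'(z')]\,\alpha''(z')\,\gamma(z-z')\,dz\,dz'\Big|\le C\|\alpha''\|_2^2 ,$$
which is (7).

For $l\le l'$, the Cauchy-Schwarz inequality for the form now gives
$$|\omega(B_{l'}B_l)|=|(B_{l'},A_l)|\le C\sqrt{l/l'} .$$
The average $B=m^{-1}\sum_{k=1}^mB_{2^kl}$ therefore has $\omega(B^2)\le C/m$.

Let $A$ be local and self-adjoint. For large $l$, Eq. (3) gives $i[B,A]=\delta_{g'}A$, because each profile entering $B$ equals $x$ on a large neighbourhood of the support of $A$. Hence
$$\mathbb E|\tilde\omega(\delta_{g'}A)|\le2\,\omega(B^2)^{1/2}\omega(A^2)^{1/2}\le C_A/\sqrt m .$$
Let $m\to\infty$ and combine this with (4) and (5). For every $g\in\mathcal G$ and every local $A$,
$$\tilde\omega(\delta_gA)=0\quad\text{a.s.}\tag{8}$$

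*Step 5: Translations.* We approximate the momentum by $Q_g$ with $g(\lambda)=b\,\bar g(\lambda/b)$. Here $b\ge1$, and $\bar g\in\mathcal G$ has range 1 and $\bar g'(0)=1$. Then $g$ has range $1/b$, $\int|a||\hat g|(da)\le C$, and $|g'-1|\le C|\lambda|/b$.

Fix a real $\phi\in C_c^\infty$, and restrict $x_i$ to an interval of length $1/b$ centred at $z$. For $|a|\le1/b$, the operator $t_i(a)$ then changes $A_\phi-\phi'(z)X$ by at most $C|a|/b$. These intervals have bounded overlap after the displacement, so Bernstein's inequality gives
$$\big\|i[g_i,A_\phi]-\phi'(x_i)(g')_i\big\|\le C/b .$$
The operator inside the norm vanishes unless $x_i$ is near the support of $\phi$. Also, by (L),
$$\sum_i\|[(g')_i-1]\Psi\|^2\le C\langle H\rangle/b^2 .$$
Summing over $i$, integrating over translations and using Cauchy-Schwarz, we find
$$\frac1R\int\big|\omega_x(\delta_gA_\phi-A_{\phi'})\big|\,dx\le C/b .$$

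By (8) and uniform integrability, $R^{-1}\int|\omega_x(\delta_gA_\phi)|\,dx\to0$. Letting $b\to\infty$ afterwards gives $\|(\rho_R*\phi)'\|_1=o(R)$ for every test function $\phi$. Finally,
$$\|\rho_R'\|_1\le2\sqrt{\langle N\rangle\langle H\rangle}\le CR,$$
so $\|\rho_R-\rho_R*\phi\|_1/R$ is uniformly small for a narrow mollifier $\phi$. Every subsequence has a further subsequence to which this argument applies, and the theorem follows. ∎

*Proof of (2) at $T=0$.* The densities $\rho_j$ of the cell states of Appendix C sum to $\rho$. Hence $D_\sigma(a)\le(R/\sigma)\sum_jD_j$, where $D_j=R^{-1}\|\rho_j(\cdot+a)-\rho_j\|_1$. By (S) and the moment bound (C1), cells with $|\xi|>k$ or $\langle H+N\rangle_j>kR$ contribute $O(k^{-1/2})$. For the other cells, $D_j\le2k$.

Along a subsequence, the convergence in Proposition 2 holds for almost every $\xi$. Theorem 3 then gives $D_{j(\xi)}\to0$ on those other cells. Bounded convergence, followed by $k\to\infty$, proves (2). ∎

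***Shock waves at finite temperature.***—For $T>0$ there is a short quantitative argument, a dynamical version of the relative entropy method of Fröhlich and Pfister [24]. Let $\Gamma$ be the initial Gibbs state in the $N$-particle sector, let $\Gamma^a$ be its translate, and let $V(x)=U(x/\sigma)$. Translation changes neither the entropy nor $\langle H\rangle$, so
$$S(\Gamma^a\|\Gamma)=\frac1T\Big\langle\sum_i[V(x_i+a)-V(x_i)]\Big\rangle .$$
This is nonnegative for all $a$, so its linear term vanishes. It therefore equals $a^2/2l_*^2+o(a^2)$, where $l_*^{-2}=T^{-1}\langle\sum_iV''(x_i)\rangle$.

Pinsker's inequality, applied to many small shifts, gives $\|\Gamma^a-\Gamma\|_1\le|a|/l_*$. The evolution commutes with translations and preserves this norm. Hence the $N$-particle density satisfies
$$\int|\rho_N(x+a,t)-\rho_N(x,t)|\,dx\le N|a|/l_*\tag{9}$$
for all $N$, $c$, $\sigma$ and $t$. Here $l_*^{-2}\le CN/\sigma^2$, and $N/\sigma$ converges in mean to a constant (Appendix C). This proves (2) and completes the proof of Theorem 1. ∎

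For orientation, a Thomas-Fermi estimate gives $l_*\sim l_h\sqrt{\sigma/l_T}$, with healing length $l_h$ and thermal coherence length $l_T$. Equation (9) then suppresses fringes of period $l_h$ once $\sigma\gg l_T$, which is the trend observed in Ref. [4].

***Summary.***—At any fixed repulsion and any temperature, GHD gives the Euler limit of the mean density itself, including the interior of a quantum shock wave. At zero temperature, a split Fermi sea minimizes many charges at once. These charges and their Galilean currents generate every finite-range flow in $\mathcal G$, and through them translations. Quantum fluctuations prevent any of these symmetries from being broken.

This does not conflict with the finite-size data of Ref. [4]. The Gross-Pitaevskii equation takes the weak-coupling limit first, whereas we fix $c$ and widen the bump. Our proof gives no rate of convergence to GHD, and we expect slow convergence at zero temperature and weak coupling. We have treated release on the line; rings, the Newton's cradle and diffusive corrections are not covered.

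***Appendix A: Finite-range charges.***—Put $\theta(\lambda)=\arctan(\lambda/c)$, so that $\theta'=\pi K$, and put $s_{ij}=\mathrm{sgn}(x_i-x_j)$. For any $\Psi\in L^2(\mathbb R^N)$, symmetric or not, define
$$(W\Psi)(\lambda)=\int\frac{d^Nx}{(2\pi)^{N/2}}\,e^{-i\lambda\cdot x}\prod_{i<j}s_{ij}e^{-is_{ij}\theta(\lambda_i-\lambda_j)}\,\Psi(x).\tag{A1}$$
We use two known completeness theorems.

1. $W$ maps the symmetric functions unitarily onto the antisymmetric ones, and turns $H$ into multiplication by $\sum\lambda_i^2$ [25].
2. On a ring of length $L$, the Bethe states form an orthogonal basis. They are labelled by sets of distinct $I_k\in\mathbb Z+(N+1)/2$, with $L\lambda_k+2\sum_l\theta(\lambda_k-\lambda_l)=2\pi I_k$ [19,26].

With $y_i=i\partial/\partial\lambda_i$, differentiating (A1) gives the operator identity of Doyon and Hübner [13],
$$y_iW=Wx_i+\pi\sum_{j\ne i}K(\lambda_i-\lambda_j)\,W s_{ij}.\tag{A2}$$

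*Proof of (L).* For $a\in\mathbb R^N$ let $t(a)=W^*e^{-ia\cdot\lambda}W$. In its kernel from $x$ to $x'$, the factors of pairs that keep their order cancel. Each inverted pair, with $x_k<x_l$ and $x_k'>x_l'$, contributes
$$-e^{2i\theta(\lambda_k-\lambda_l)}=\int_{[0,\infty)}e^{iu(\lambda_k-\lambda_l)}\,[\delta_0(du)-2ce^{-cu}du].$$
Integrating over $\lambda$ imposes, for $d=x'-x$,
$$d+\sum_{\text{inverted}}u_{kl}(e_k-e_l)=a,\qquad u_{kl}\ge0 .$$
In particular, $\sum d_k=\sum a_k$.

Every inverted pair has $d_k>d_l$. Multiply the $k$th equation by $\mathrm{sgn}\,d_k$ and sum over a connected component $\mathcal C$ of the graph of inversions. The terms containing $u_{kl}$ are nonnegative, so
$$\sum_{k\in\mathcal C}|d_k|\le\sum_{k\in\mathcal C}|a_k|.\tag{A3}$$
A component on which $a$ vanishes is thus a single unmoved particle. It follows that $W^*W=1$ and $\|t(a)\|\le1$.

The segments joining $x_k$ to $x_k'$ intersect for inverted pairs. Each component therefore lies in an interval of length at most $|a|_1$. Cut the line at points farther than $|a|_1$ from every $x_i$ with $a_i\neq0$. No particle or inversion crosses a cut, so the kernel factorizes into the corresponding kernels for the groups of particles between cuts.

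Taking $t_i(a)=t(ae_i)$ gives $g_i=W^*g(\lambda_i)W$ and $\|g_i\Psi\|\le\|g(\lambda_i)W\Psi\|$. This proves (L).

*Line and ring.* Let a bosonic $\Psi$ be supported in an interval, and let a ring contain the $r$-neighbourhood of that interval. For $g$ of range $r$, the state $Q_g\Psi$ also fits in the ring. Its overlap with a ring Bethe state is proportional to $(WQ_g\Psi)(\lambda)=\sum_kg(\lambda_k)(W\Psi)(\lambda)$. This identity holds at every $\lambda$ by continuity. By completeness, the line and ring charges agree on $\Psi$.

*Proof of (P).* Use a ring of length $L=R+2r+1$. The counting function
$$I(\lambda)=\frac1{2\pi}\Big[L\lambda+2\sum_l\theta(\lambda-\lambda_l)\Big]$$
is increasing, and its values at the $\lambda_k$ differ by at least 1. Hence $\sum_kG(\lambda_k)\le\int G\,dI+\mathrm{TV}(G)$. Since $\int G\,dI=L\int G/2\pi+\sum_k(K*G)(\lambda_k)$, (P) follows.

*Proof of (S).* This is a standard local exclusion argument [27]. By scaling, two particles in a Neumann interval of length $d\le1$ have energy at least $e_0/d$, with $e_0=e_0(c)>0$. Averaging over pairs shows that $n$ particles have energy at least $e_0(n-1)/2d$. If $n_I\ge2|I|+2$, divide $I$ into $\lfloor n_I/2\rfloor$ equal parts to get $H_I\ge e_0n_I\lfloor n_I/2\rfloor/4|I|$. Otherwise $n_I^2\le4|I|n_I$.

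***Appendix B: Moments of the local particle number.***—In the setting of Theorem 3, let $n_j$ count the particles in $[j,j+1)$, and put $\tilde n_j=n_{j-1}+n_j+n_{j+1}$. Define
$$\mathcal M(n)=\limsup_{R\to\infty}\frac1R\sum_j\langle n_j1(n_j\ge n)\rangle\le C .$$
Fix $p$. Choose a real Schwartz function $\bar w$ of range 1 with $\bar w=1+O(|\lambda|^p)$ at the origin. Put $w(\lambda)=\bar w(\lambda/b)$, with $b\ge1$.

The Lorentzians $\ell_b=b/(b^2+\lambda^2)$ satisfy $K*\ell_b=\ell_{b+c}$. For $G=\sum_{k=0}^{m-1}\ell_{b+kc}$ we therefore have
$$w^2\le Cb\,\ell_b\le Cb\,[G-K*G+1/(mc)],$$
with $\int G=\pi m$ and $\mathrm{TV}(G)\le2m$. For $\tilde n$ particles in an interval of length 3, take $m=\lceil\sqrt{\tilde n}\rceil$. Then (P) gives $Q_{w^2}\le Cb\sqrt{\tilde n}$.

Let $F_i$ be the indicator that the unit interval containing $x_i$ holds at least $n$ particles, and split
$$F_i\Psi=F_iw_i\Psi+F_i(1-w)_i\Psi .$$
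Apply (L) within three adjacent intervals. This gives
$$\sum_i\|F_iw_i\Psi\|^2\le Cb\sum_j\big\langle\sqrt{\tilde n_j}\,1(\tilde n_j\ge n)\big\rangle\le\frac{Cb}{\sqrt n}\sum_j\langle n_j1(n_j\ge n/3)\rangle .$$
Since $\Sigma$ is bounded,
$$\sum_i\|(1-w)_i\Psi\|^2\le\langle Q_{(1-w)^2}\rangle\le R\,[Cb^{-2p}+o(1)].$$
Taking $b=n^{1/4}$ yields
$$\mathcal M(n)\le Cn^{-1/4}\mathcal M(n/3)+Cn^{-p/2}.$$
By induction, $\mathcal M(n)=O(n^{-p/2})$. As $p$ is arbitrary, all moments $\omega(n_I^p)$ are finite.

***Appendix C: Fluid cells and the initial state.***—We first show that, at each fixed $\tau$,
$$\Big\langle H+\sum_i(1+x_i^2/\sigma^2)\Big\rangle\le C\sigma .\tag{C1}$$
Put $H'=H+u_0\sum_i(1+x_i^2/\sigma^2)$. By (S), $H+\sum U\ge H'/2-C\sigma$. Comparison with the trapped ideal gas gives $\langle H'\rangle/4-TS\ge-C\sigma$, where $S$ is the von Neumann entropy. The initial grand potential is nonpositive, so (C1) holds at $\tau=0$. It persists because $\langle\sum x_i^2\rangle^{1/2}$ grows at a rate of at most $2\langle H\rangle^{1/2}$.

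*Cells.* Let $z_j=z_0+jR$. By averaging over $z_0$, choose it so that the mean number of particles within $\sqrt R$ of the points $z_j$ is $o(\sigma)$. Take smooth $\chi_j$ supported in $[z_j,z_{j+1}+1]$, with bounded derivatives and $\sum\chi_j^2=1$. Give each particle the cell label $j$ with amplitude $\chi_j(x_i)$.

This is the usual localization isometry into a product of Fock spaces [28]. Cell $j$ has density $\chi_j^2\rho$. The total kinetic energy rises by $\sum_j\int\chi_j'^2\rho=o(\sigma)$, and the interaction energy does not rise.

Place each cell in the middle of a ring of length $L=R+3\sqrt R$, and measure the Bethe numbers of all the rings. Set $\nu_j=L^{-1}\sum_k\delta_{\lambda_k}$. By (C1), along a subsequence,
$$\frac R\sigma\sum_j\delta_{z_j/\sigma}\otimes\mathrm{Law}(\nu_j)\to d\xi\,\Pi_\xi .$$
Write $\mathbb E_\xi$ for the average over $\Pi_\xi$. By (S), the masses of the $\nu_j$ are uniformly integrable, so bounded continuous linear statistics pass to the limit.

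The map $q_\nu(\lambda)=\lambda+2(\theta*\nu)(\lambda)$ sends $\lambda_k$ to $2\pi I_k/L$. The image of $\nu$ under $q_\nu$ depends continuously on $\nu$. The $I_k$ are distinct, so in the limit this image has density at most $1/2\pi$. Since $q_\nu'=2\pi f_s$, the law $\Pi_\xi$ is concentrated on admissible densities, and the image has density $\vartheta/2\pi$.

We claim that
$$\liminf\frac{\langle H+\sum U\rangle}\sigma\ge\int d\xi\,\mathbb E_\xi\!\int(\lambda^2+U)f,\qquad\limsup\frac S\sigma\le\int d\xi\,\mathbb E_\xi\,s(f).\tag{C2}$$
The first bound is Fatou's lemma. For the second, $S$ is at most the Shannon entropy of the measured occupations of the sites $q=2\pi\lfloor I\rfloor/L$.

Outside the square $|\xi|,|q|\le k$, use $h(p)\le pw+e^{-w}$ at each site, with $w=\kappa(|\xi|+|q|)$. Since $|q_\nu(\lambda)-\lambda|\le\pi\int d\nu$, (S) and (C1) bound this contribution to $S/\sigma$ by $C\kappa$ plus a term that vanishes as $k\to\infty$. The same estimate shows that the entropy integral in (C2) is finite.

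Inside the square, divide the $q$ axis of each cell into bins of fixed width. A bin with $m$ sites and occupied fraction $p$ has entropy at most $\ln(m+1)+m\,\mathbb Eh(p)$. The logarithms sum to $o(\sigma)$. Let $\sigma\to\infty$, then shrink the bins, then let $k\to\infty$, and finally let $\kappa\to0$. This proves (C2).

*The initial state.* Let $\varepsilon=\lambda^2-\mu-K*G$ solve the Yang-Yang equation, where $G=T\ln(1+e^{-\varepsilon/T})$. At $T=0$, $G=\max(-\varepsilon,0)$, and $\varepsilon$ is even and strictly increasing in $|\lambda|$.

The grand potential per unit length of a ring tends to $-P(\mu)=-\int G/2\pi$ [19,29]. The case $T=0$ follows by letting $T\downarrow0$, since concavity makes the finite-volume potentials uniformly Lipschitz there. For admissible $f$ of finite energy, substituting $K*f=f_s-1/2\pi$ gives
$$\int(\lambda^2-\mu)f-Ts(f)+P(\mu)=\int f_s\,[\varepsilon\vartheta+G-Th(\vartheta)]\ge0 .\tag{C3}$$
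Equality holds only for the Yang-Yang filling.

The filling determines $f$. Indeed, the difference $\delta f$ of two densities with the same filling obeys $\delta f=\vartheta\,K*\delta f$. This map strictly decreases any nonzero $L^1$ norm, because $K>0$, $\int K=1$, and $\vartheta\le1$ is integrable.

For a matching trial state, take an equilibrium state on a ring of fixed length $L_0$. Unroll it onto $[0,L_0+1]$ by the one-particle isometry $\psi\mapsto\chi(x)\psi(x\bmod L_0)$, where $\sum_n\chi(x+nL_0)^2=1$. This preserves the entropy and costs $O(1)$ in energy. Tile $[-k\sigma,k\sigma]$ with such states at the local chemical potentials. Letting $\sigma$, $L_0$ and $k$ diverge in that order gives
$$\limsup\frac{\langle H+\sum U\rangle-TS}\sigma\le-\int P(-U(\xi))\,d\xi .$$

Together with (C2) and (C3), this forces $\Pi_\xi=\delta_{f_0(\xi,\cdot)}$ at $\tau=0$. In particular, $N/\sigma\to M:=\iint f_0>0$ in mean. For $T>0$ it also forces
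$$S/\sigma\to\int s(f_0)\,d\xi .\tag{C4}$$

***Appendix D: Euler-scale evolution.***—We discard sectors carrying probability $o(1)$ and $o(\sigma)$ particles, so that $N/\sigma=M+o(1)$.

*A joint limit law.* Fix $k$, and let $a,b,p\in\mathbb R^k$ act on the first $k$ particles. In the state at time $\sigma\tau$, define
$$\Phi_\sigma(a,b,p)=\big\langle W^*E(a,b)W\,e^{ip\cdot x/\sigma}\big\rangle,\qquad E(a,b)=e^{-ia\cdot\lambda}e^{ib\cdot y/\sigma}.$$

The operator $e^{ib\cdot y/\sigma}$ shifts $\lambda$ by $b/\sigma$. In (A1), this multiplies $\Psi$ by $e^{ib\cdot x/\sigma}$. It also multiplies at most $kN$ pair factors by $e^{\mp i[\theta(\lambda-\beta)-\theta(\lambda)]}$, with $\beta=O(1/\sigma)$. The Fourier transform of $\theta'$ decays exponentially. Each such multiplier is therefore the Fourier transform of $\delta_0+\zeta$, where $\int(1+|u|)|\zeta|(du)\le C/\sigma$.

It follows that $E(a,b)W$ is a superposition of operators $e^{-ia'\cdot\lambda}Wv(x)$ with $|v|\le1$, where $v$ carries the dependence on the signs $s_{ij}$. The weights, integrated against $1+|a'|_1$, total at most $C(1+C/\sigma)^{kN}=O(1)$. By (A3) and Bernstein's inequality,
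$$\big\|[W^*E(a,b)W,\ e^{ip\cdot x/\sigma}]\big\|=O(1/\sigma).$$

The $E(a,b)$ also commute with each other up to $O(1/\sigma)$. The Gram matrix of the vectors $E(a,b)We^{ip\cdot x/\sigma}\Psi$ then shows that every limit of $\Phi_\sigma$ is positive definite. By (C1) and (A2), the $\Phi_\sigma$ are equicontinuous.

Bochner's theorem gives, along a subsequence, a consistent family of limit laws. These define an exchangeable sequence $(\xi_i,\eta_i,\lambda_i)$, where $\eta_i$ is the limit of $y_i/\sigma$. By de Finetti's theorem, the sequence is i.i.d. given a random measure $\mathsf m$.

*The limit equation.* By (S), $\mathrm{Prob}(|x_1-x_2|<\kappa\sigma)\le C\kappa$ for each fixed $\kappa$ and large $\sigma$. So $s_{ij}$ can be approximated in mean square, uniformly in large $\sigma$, by test functions of $x/\sigma$.

Take (A2) with $i=1$ and divide by $\sigma$. Multiply it on the left by the superposition of the $E(a,b)$ that represents a Schwartz function $F(\lambda,\eta)$, and on the right by a test function $u(x/\sigma)$, both of the first $k$ particles. Take the matrix element between $W\Psi$ and $\Psi$. The terms with $j\le k$ are $O(1/\sigma)$, and those with $j>k$ are equal by symmetry. In the limit,
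$$\mathbb E\big\{[\eta_1-\xi_1-\pi MK(\lambda_1-\lambda_{k+1})\,\mathrm{sgn}(\xi_1-\xi_{k+1})]\,Fu\big\}=0 .$$
Here $k$, $F$ and $u$ are arbitrary, and the sequence determines $\mathsf m$. Hence, almost surely,
$$\eta=Y[f](\xi,\lambda)\quad\mathsf m\text{-a.e.},\tag{D1}$$
where $f$ is $M$ times the $(\xi,\lambda)$ marginal of $\mathsf m$.

*Agreement with the cells.* With probability $1-o(1)$, particles $1,\dots,k$ lie in different cells and far from the cell edges. On this event, the factorization in Appendix A shows that $t(a)$ passes through the localization isometry and becomes a product of single-cell operators $t_i(a_i)$. Summing such an operator over the labels in its cell gives the measured ring charge $\sum e^{-ia_i\lambda}$.

Thus $(\xi_i,\lambda_i)_{i\le k}$ has the limiting law of $k$ particles drawn at random from the measured cells. At $\tau=0$ this gives $f=f_0$ almost surely. At any time it identifies the mean of $f$ with $\mathbb E_\xi f$.

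*Uniqueness.* In the $W$ representation the evolution is exactly $y_i\mapsto y_i+2\lambda_it$. So $(\eta_i-2\lambda_i\tau,\lambda_i)$ has the same i.i.d. law as at $\tau=0$. The $(\eta,\lambda)$ marginal of $\mathsf m$ is therefore deterministic.

This marginal determines $\mathsf m$, by the monotonicity behind the convex problem of Ref. [13]. Couple two solutions of (D1) so that they share $(\eta,\lambda)$, with positions $\xi$ and $\xi'$, and put $d=\xi-\xi'$. Subtract the two equations, multiply by $\tanh d_1$, and symmetrize over two independent samples:
$$\mathbb E[d_1\tanh d_1]+\frac{\pi M}2\,\mathbb E\big\{K(\lambda_1-\lambda_2)[\mathrm{sgn}(\xi_1-\xi_2)-\mathrm{sgn}(\xi_1'-\xi_2')](\tanh d_1-\tanh d_2)\big\}=0 .$$
Both terms are nonnegative, so $d=0$.

Thus $f=:f_\tau$ is deterministic and independent of the subsequence. It equals $\mathbb E_\xi f$, so it is admissible. Since $\partial_\xi Y=2\pi f_s$, its image under $(\xi,\lambda)\mapsto(Y-2\lambda\tau,\lambda)$ has density $\vartheta_\tau/2\pi$. This image does not depend on $\tau$, which is Eq. (1). The same change of variables shows that
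$$\int s(f_\tau)\,d\xi=\frac1{2\pi}\iint h(\hat\vartheta)$$
is conserved.

*Proof of Proposition 2.* We upgrade this weak limit by extremality and strict concavity, as in Ref. [30]. At $T=0$, $\vartheta_\tau$ takes only the values 0 and 1. Both $f$ and $f_s-f$ are nonnegative and affine in $f$, so $\mathbb E_\xi f=f_\tau$ forces $\vartheta=\vartheta_\tau$ almost surely.

For $T>0$, let $\mathcal D$ be the binary relative entropy. Direct substitution gives
$$s(f_\tau)-\mathbb E_\xi s(f)=\mathbb E_\xi\int f_s\,\mathcal D(\vartheta\|\vartheta_\tau)\,d\lambda .$$
The entropy $S$ is conserved. By (C2) and (C4), the left side therefore has a nonpositive integral over $\xi$, and again $\vartheta=\vartheta_\tau$.

In both cases $\Pi_\xi=\delta_{f_\tau(\xi,\cdot)}$, which is the stated convergence in measure. Uniform integrability and (C1) give the $L^1$ convergence of the cell averages.

It remains to count the Fermi points at $T=0$. Initially the filled region is $|\lambda|\le\Lambda(-U(\xi))$ over the set $U<0$, where the Fermi rapidity $\Lambda$ increases with the chemical potential. Its boundary has finite length, because $U$ has finitely many monotone pieces.

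The filling vanishes outside a fixed bounded set of rapidities, so $f_s$ is uniformly bounded. Also $|\partial_\lambda Y|\le\pi M\|K'\|_\infty$. The changes of variables in Eq. (1) are therefore bi-Lipschitz, and the boundary at time $\tau$ again has finite length. Almost every line of constant $\xi$ meets it in finitely many points. ∎
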